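\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ess}{\operatorname{Ess}}
\newcommand{\Cont}{\operatorname{Cont}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{Proper commensurating actions and groups of finite exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every finitely generated group is the quotient, by a solvable normal subgroup of exponent dividing $8$, of a finitely generated group acting metrically properly on a CAT(0) cube complex. The main application is the existence of an infinite finitely generated group of finite exponent with such an action, that is, with Property PW. We also obtain an infinite finitely generated amenable torsion group with Property PW. The kernel in our construction has derived length at most three, and we show that this bound is optimal.
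\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Background and main application}
Let a group $G$ act on a set $X$. A subset $A\subset X$ is \emph{commensurated} if the function
\[\nu_A(g)=|gA\triangle A|\]
takes finite values, and such functions are called \emph{cardinal-definite}. The group has \emph{Property FW} if all its cardinal-definite functions are bounded. It has \emph{Property PW} if one of them is proper, meaning that its sublevel sets are finite. By Sageev's construction \cite{Sageev}, Property PW amounts to the existence of a metrically proper action on a CAT(0) cube complex, possibly of infinite dimension. It implies the Haagerup property. We refer to Cornulier's survey \cite{Cor} for these facts.

Finite-dimensional cube complexes leave no room for counterexamples to Burnside's problem: a finitely generated torsion group acting on one fixes a point \cite{Sageev}. Genevois, Lonjou and Urech extended this to all complexes without an infinite increasing chain of cubes \cite{GLU}. In general the situation is different. Osajda proved that if the free Burnside group $B(m,n)$ is infinite, then $B(m,kn)$ acts without fixed points on a CAT(0) cube complex for every $k\ge2$, and hence fails Kazhdan's Property (T) \cite{Osajda}.

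Properness is a much stronger requirement. The Grigorchuk group acts on a CAT(0) cube complex with finite stabilizers \cite{Schneeberger}. Nevertheless, Matte Bon, Nekrashevych and Zheng recently showed that it does not have Property PW, and neither does any finitely generated contracting self-replicating regular branch group \cite{MNZ}. In the positive direction, Coulon and Guirardel announced in 2016 a non-amenable finitely generated torsion group acting properly on a CAT(0) cube complex \cite{CG}; the announced statement gives no bound on the orders of the elements. This leaves the cubical form of the bounded Burnside problem:
\begin{quote}
\emph{Must a finitely generated group of finite exponent with Property PW be finite?}
\end{quote}
The answer is negative (see Theorem \ref{t-burnside}).

\begin{thm*}
There is an infinite $2$-generated group of finite exponent that acts metrically properly on a $\mathrm{CAT}(0)$ cube complex.
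\end{thm*}

The only input from the theory of Burnside groups is the fact that infinite ones exist. We use no small cancellation argument.

\subsection*{Main results}
The theorem above is a special case of a statement about arbitrary groups: every obstruction to Property PW disappears in a suitable extension with solvable kernel of finite exponent.

\begin{introthm}\label{t-intro-cover}
Let $Q$ be a group generated by $m<\infty$ elements, and let $k\ge2$. There is an exact sequence
\[1\longrightarrow K\longrightarrow G\longrightarrow Q\longrightarrow 1\]
such that:
\begin{itemize}
\item $G$ is generated by $m$ elements and has Property PW;
\item $K$ is solvable of derived length at most $3$, and its exponent divides $k^3$.
\end{itemize}
\end{introthm}

There is no further hypothesis on $Q$, which may for instance be infinite with Property (T). This case shows that the derived length cannot be lowered.

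\begin{introthm}\label{t-intro-sharp}
Let $G$ be a finitely generated group with Property PW. If $G$ has a metabelian torsion normal subgroup $K$ such that $G/K$ has Property (T), then $G$ is finite.
\end{introthm}

The group $G$ in Theorem \ref{t-intro-cover} inherits from $Q$ the properties of being amenable, of being torsion, and of satisfying a law. Thus the negative results of \cite{MNZ} have the following counterpart. Recall that the Sierpi\'nski carpet group is the infinite finitely generated amenable group with Property FW found there.

\begin{introcor}\label{c-intro-amenable}
The first Grigorchuk group and the Sierpi\'nski carpet group are quotients of finitely generated amenable groups with Property PW, by solvable normal subgroups of exponent dividing $8$. In particular, there is a finitely generated amenable $2$-group with Property PW which is not elementary amenable.
\end{introcor}

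Let us describe the construction and its origins. Write $Q=F/N$ with $F$ free, and set $N_0=N$ and $N_{i+1}=[N_i,N_i]N_i^k$. The group $F/N_1$ is Osajda's \emph{cubization} of $Q$ \cite{Osajda}. In its Cayley graph, the preimage of an edge of the Cayley graph of $Q$ serves as a wall; walls of this kind appear earlier in the work of Arzhantseva, Guentner and \v{S}pakula \cite{AGS}. We use the same walls, in a group $G$ lying between $F/N_3$ and $F/N_2$. They count the edges that are crossed by \emph{every} word representing a given element. This is close to the notion of \emph{content} studied for finite groups by Auinger, Bitterlich and Otto \cite{ABO}, from whom we borrow the word.

The obstacle to properness is a path that goes far away, runs along a short relator, and comes back. In $F/N_1$ the two long journeys cancel, and only the short loop is remembered. The same difficulty arises for a distant lamp in a wreath product. Cornulier, Stalder and Valette overcome it using walls of the base group \cite{CSV}, but our base group $Q$ need not have any useful walls.

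The new ingredient is a truncation of the Magnus embedding \cite{Magnus}. Each time a path crosses an edge $e$, we record its past flow \emph{only on the edges that are closer to the origin than $e$}. A record of this kind cannot involve a distant edge without involving many edges. Truncation destroys translation invariance, so it defines a subgroup $H$ between $N_2$ and $N_1$ which need not be normal in $F$. Invariance is then restored by one more abelian extension, whose coordinates are indexed by the cosets of $H$.

The method does not decide whether the free Burnside groups themselves have Property PW, nor whether there are infinite finitely generated examples of prime exponent or of intermediate growth.

\subsection*{Organization of the paper}
Section \ref{s-prelim} fixes notation and describes the commensurating action that we use. Section \ref{s-trunc} introduces the truncated Magnus embedding. Theorem \ref{t-intro-cover} is proved in Section \ref{s-cover}, in the more precise form of Theorem \ref{t-cover}. Section \ref{s-sharp} contains the proof of Theorem \ref{t-intro-sharp} and is independent of the rest. The applications to torsion groups are deduced in Section \ref{s-burnside}.

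\section{Preliminaries on flows and commensurating actions}\label{s-prelim}

\subsection{Cayley graphs and flows}
Fix an integer $k\ge2$ and let $R=\Z/k\Z$. For a set $Y$, we write $R^{(Y)}$ for the free $R$-module with basis $Y$. A map $Y\to Y'$ extends linearly to a map $R^{(Y)}\to R^{(Y')}$, called the push-forward.

Let $F$ be the free group on a finite set $S$, let $N\unlhd F$, and let $w\mapsto\bar w$ be the projection to $Q=F/N$. The Cayley graph $\Gamma$ of $Q$ has vertex set $Q$ and edge set $E=Q\times S$, where $(q,s)$ is oriented from $q$ to $q\bar s$. Loops and multiple edges are allowed, and paths may cross edges in either direction. The same conventions apply to every quotient of $F$, and to $F$ itself, whose Cayley graph is a tree. Groups act on their Cayley graphs on the left.

For $w\in F$, let $[1,w]$ be the geodesic from $1$ to $w$ in the tree. Let $P(w)\subset E$ be the image of its set of edges under $(u,s)\mapsto(\bar u,s)$. Thus
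\begin{equation}\label{e-P}
\bar w\,P(w^{-1})=P(w),\qquad\text{and}\qquad P(u)\subset P(w)\ \text{ for every vertex $u$ of }[1,w].
\end{equation}

Let $c(w)\in R^{(F\times S)}$ be the sum of the edges of $[1,w]$, each with sign $+$ or $-$ according to the direction in which it is crossed. For a subgroup $L\le F$, not necessarily normal, let
\[c_L(w)\in R^{(F/L\times S)}\]
be the push-forward of $c(w)$ under the $F$-equivariant map $(u,s)\mapsto(uL,s)$. We have
\begin{equation}\label{e-cocycle}
c(uw)=c(u)+u\,c(w),\qquad c_L(uw)=c_L(u)+u\,c_L(w).
\end{equation}
When $L$ is normal, $c_L(w)$ is the \emph{flow} modulo $k$ of the path labelled by $w$ in the Cayley graph of $F/L$. The next lemma is the classical Magnus embedding theorem, with coefficients in $R$.

\begin{lemma}\label{l-magnus}
Let $L\unlhd F$. Then $c_L(u)=c_L(w)$ if and only if $u^{-1}w\in[L,L]L^k$.
\end{lemma}

\begin{proof}
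By \eqref{e-cocycle} we may assume that $u=1$. In the Cayley graph of $F/L$, the $1$-chain $c_L(w)$ has boundary $wL-L$. So it can vanish only if $w\in L$. The fundamental group of this graph is $L$, and its module of $1$-cycles over $R$ is its first homology with coefficients in $R$. The restriction of $c_L$ to $L$ is the Hurewicz map to this module, whose kernel is $[L,L]L^k$.
\end{proof}

As in the introduction, set $N_0=N$ and $N_{i+1}=[N_i,N_i]N_i^k$. These are normal subgroups of $F$.

\subsection{Essential edges}
Let $M\le N$ be a normal subgroup of $F$, and let $G=F/M$. The Cayley graph $\Gamma_G$ of $G$ covers $\Gamma$, and $G$ acts on $E$ through $Q$.

\begin{defin}
The set of \emph{essential edges} of $g\in G$ is
\[\Ess(g)=\bigcap_{w\in F,\ wM=g}P(w).\]
\end{defin}

This is a finite subset of $E$.

\begin{lemma}\label{l-walls}
The function $g\mapsto2|\Ess(g)|$ is cardinal-definite on $G$.
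\end{lemma}

\begin{proof}
For $e\in E$, let $\Gamma_G^e$ be the graph obtained from $\Gamma_G$ by deleting all the edges above $e$ and keeping all the vertices. Put
\[X=\{(e,U)\colon e\in E,\ U\text{ is a connected component of }\Gamma_G^e\},\]
with the action $g(e,U)=(ge,gU)$, and let $A=\{(e,U)\in X\colon 1\in U\}$. Then $gA=\{(e,U)\in X\colon g\in U\}$. Hence an edge $e$ contributes two elements to $gA\triangle A$ if $1$ and $g$ lie in different components of $\Gamma_G^e$, and none otherwise.

The reduced paths from $1$ to $g$ in $\Gamma_G$ are the images of the geodesics $[1,w]$ with $wM=g$. Such a path lies in $\Gamma_G^e$ exactly when $e\notin P(w)$. So $1$ and $g$ lie in different components if and only if $e\in\Ess(g)$.
\end{proof}

\section{A truncated Magnus embedding}\label{s-trunc}

We abbreviate $\varphi=c_N\colon F\to R^{(E)}$. For $q\in Q$, let $|q|$ be the distance from $1$ to $q$ in $\Gamma$. The \emph{level} $|e|$ of an edge $e\in E$ is the minimum of $|q|$ over its endpoints $q$. There are finitely many edges of each level. For $f\in R^{(E)}$ and $n\ge0$, we denote by $f_{<n}$ the chain obtained from $f$ by erasing all the edges of level at least $n$.

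\begin{lemma}\label{l-cuts}
If $u\in F$ and $n\le|\bar u|$, then the support of $\varphi(u)_{<n}$ has at least $n$ elements.
\end{lemma}

\begin{proof}
Let $0\le j<n$ and let $B_j=\{q\in Q\colon|q|\le j\}$. The boundary of $\varphi(u)$ is the difference of the vertices $\bar u\notin B_j$ and $1\in B_j$. The sum of its coefficients over $B_j$ is therefore $-1$, which is non-zero in $R$. Hence some edge in $\supp\varphi(u)$ has exactly one endpoint in $B_j$. This edge has level $j$.
\end{proof}

Define a map $\tau\colon F\times S\to E\times R^{(E)}$ by
\[\tau(u,s)=\bigl(e,\ \varphi(u)_{<|e|}\bigr),\qquad\text{where }e=(\bar u,s).\]
Here $\Omega=E\times R^{(E)}$ is regarded just as a set.

\begin{defin}
For $w\in F$, let $D(w)\in R^{(\Omega)}$ be the push-forward of $c(w)$ under $\tau$. The \emph{content} of $w$ is the set of edges that occur in $D(w)$:
\[\Cont(w)=\bigcup_{(e,f)\in\supp D(w)}\bigl(\{e\}\cup\supp f\bigr)\ \subset E.\]
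Finally, let $H=\{h\in N_1\colon D(h)=0\}$.
\end{defin}

\begin{prop}[First key step]\label{p-content}
The set $H$ is a subgroup of $F$ with $N_2\le H\le N_1$. Moreover:
\begin{enumerate}
\item $D(u)=D(w)$ if and only if $Hu=Hw$. In particular, $\Cont(w)$ depends only on $Hw$.
\item $\Cont(w)\subset P(w)$ for every $w\in F$.
\item For every $r\ge0$, only finitely many cosets $Hw$ satisfy $|\Cont(w)|\le r$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $h\in N_1$. Then $\bar h=1$, and $\varphi(h)=0$ by Lemma \ref{l-magnus}. By \eqref{e-cocycle} we get $\varphi(hu)=\varphi(u)$, and so $\tau(hu,s)=\tau(u,s)$, for all $(u,s)\in F\times S$. Pushing forward the identity $c(hw)=c(h)+h\,c(w)$ gives
\begin{equation}\label{e-D}
D(hw)=D(h)+D(w)\qquad(h\in N_1,\ w\in F).
\end{equation}
In particular $D$ restricts to a homomorphism from $N_1$ to an abelian group of exponent dividing $k$. Its kernel $H$ is therefore a subgroup containing $N_2$.

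(1) If $Hu=Hw$, then $D(u)=D(w)$ by \eqref{e-D}. Conversely, suppose that $D(u)=D(w)$. Pushing forward under the projection $\Omega\to E$, we find $\varphi(u)=\varphi(w)$. By Lemma \ref{l-magnus} and the normality of $N_1$, we can write $w=hu$ with $h\in N_1$. Now \eqref{e-D} shows that $D(h)=0$.

(2) Every $(e,f)\in\supp D(w)$ equals $\tau(u,s)$ for some edge $(u,s)$ of $[1,w]$. Then $e\in P(w)$. Since $u$ is a vertex of $[1,w]$, we also have $\supp f\subset\supp\varphi(u)\subset P(u)\subset P(w)$.

(3) Suppose that $|\Cont(w)|\le r$, and let $(e,f)=\tau(u,s)$ belong to $\supp D(w)$. The vertex $\bar u$ is an endpoint of $e$, so $|e|\le|\bar u|$. Lemma \ref{l-cuts} gives
\[|e|\le|\supp f|\le r.\]
Because of the truncation, every edge in $\supp f$ has level less than $|e|$, hence less than $r$. Thus $\supp D(w)$ is contained in a finite subset of $\Omega$ that depends only on $r$. As $R$ is finite, there are finitely many possibilities for $D(w)$, and we conclude by (1).
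\end{proof}

\begin{remark}
Without truncation one would get $H=N_2$. Statements (1) and (2) would still hold, but (3) would in general fail. To see why, fix $z\in N_1\setminus N_2$ and $y\in N\setminus N_1$, and conjugate $z$ by $uyu^{-1}$. This adds $\bar u\varphi(y)$ to the second coordinate of each term of the untruncated $D(z)$. As $\bar u$ goes to infinity, we obtain infinitely many values, each involving a bounded number of edges.
\end{remark}

\section{Extensions with Property PW}\label{s-cover}

Let $H$ be the subgroup from Section \ref{s-trunc}, and set
\[M=\{w\in F\colon c_H(w)=0\}.\]

\begin{thm}\label{t-cover}
The set $M$ is a normal subgroup of $F$ with $N_3\le M\le N_2$. On the group $G=F/M$, the cardinal-definite function $g\mapsto2|\Ess(g)|$ is proper.
\end{thm}

We first check the algebraic assertions.

\begin{lemma}\label{l-normal}
We have $M\unlhd F$ and $N_3\le M\le N_2$. The map $c_H$ induces an injection of $F/M$ into $R^{(F/H\times S)}$.
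\end{lemma}

\begin{proof}
Since $H\le N_1$, the chain $c_{N_1}(w)$ is a push-forward of $c_H(w)$. So $M\subset N_2$ by Lemma \ref{l-magnus}.

The subgroup $N_2$ is normal in $F$ and contained in $H$, so it acts trivially on $F/H$. By \eqref{e-cocycle}, the restriction of $c_H$ to $N_2$ is a homomorphism to an abelian group of exponent dividing $k$. Its kernel is $M$, which is thus a subgroup containing $N_3$. For $x\in N_2$ and $u\in F$ we have
\[c_H(uxu^{-1})=c_H(u)+u\,c_H(x)+u\,c_H(u^{-1})=u\,c_H(x),\]
so $M$ is normal. Finally, $c_H(w)-c_H(u)=u\,c_H(u^{-1}w)$ vanishes exactly when $uM=wM$.
\end{proof}

We may therefore write $c_H(g)$ for $g\in G=F/M$. A left coset $uH$ determines the right coset $Hu^{-1}$, and hence the set $\Cont(u^{-1})$. It also determines $\bar u$, because $H\le N$. Geometrically, $uH$ records the path labelled by $u$ read backwards, with the truncation centred at its endpoint. The next lemma says that no representative of $g$ can avoid the edges in such a record.

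\begin{lemma}[Second key step]\label{l-essential}
Let $g\in G$ and $(uH,s)\in\supp c_H(g)$. Then $\bar u\Cont(u^{-1})\subset\Ess(g)$.
\end{lemma}

\begin{proof}
Let $w\in F$ be any representative of $g$. The coefficient of $(uH,s)$ in $c_H(w)$ is non-zero, so $[1,w]$ has an edge $(v,s)$ with $vH=uH$. Then $\bar v=\bar u$ and $Hv^{-1}=Hu^{-1}$. By parts (1) and (2) of Proposition \ref{p-content} and by \eqref{e-P},
\[\bar u\Cont(u^{-1})=\bar v\Cont(v^{-1})\subset\bar v\,P(v^{-1})=P(v)\subset P(w).\]
The left-hand side does not depend on $w$, and the lemma follows by intersecting over all representatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-cover}]
By Lemmas \ref{l-normal} and \ref{l-walls}, only properness remains to be proved. Fix $r\ge0$. By Proposition \ref{p-content}(3), the set
\[Y_r=\{uH\in F/H\colon|\Cont(u^{-1})|\le r\}\]
is finite. If $|\Ess(g)|\le r$, then $c_H(g)$ is supported in $Y_r\times S$ by Lemma \ref{l-essential}. Since $c_H$ is injective on $G$, there are at most $k^{|Y_r||S|}$ such elements $g$.
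\end{proof}

\begin{proof}[Proof of Theorem \ref{t-intro-cover}]
Write $Q=F/N$ with $|S|=m$, and let $G=F/M$ be given by Theorem \ref{t-cover}. The kernel $K=N/M$ of $G\to Q$ is a quotient of $N/N_3$. The latter group has a normal series of length three whose factors are abelian of exponent dividing $k$.
\end{proof}

\begin{remark}
Every countable group embeds in a finitely generated group, and Property PW passes to subgroups. By taking preimages, we see that Theorem \ref{t-intro-cover} holds for every countable group $Q$, with $G$ countable.
\end{remark}

\section{Extensions of Kazhdan groups}\label{s-sharp}

In this section we prove Theorem \ref{t-intro-sharp}. The notation of the previous sections is no longer in force, and all groups are countable.

\subsection{Finite normal subgroups}

\begin{lemma}\label{l-finite-normal}
If a finitely generated group $G$ has Property PW, then the union $W$ of its finite normal subgroups is finite.
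\end{lemma}

\begin{proof}
A cardinal-definite function on a finitely generated group differs by a bounded function from a finite sum of functions $\nu_A$, where $A$ is an infinite commensurated subset of a transitive $G$-set $X$, with infinite complement (see \cite[\S2.2]{MNZ}). It is enough to show that each such $\nu_A$ is bounded on $W$.

Fix a finite generating set. Let $b<\infty$ be the number of edges of the Schreier graph of $X$ with exactly one endpoint in $A$. Let $L\unlhd G$ be finite. Its orbits in $X$ have a common size $d$, and the Schreier graph of $X$ is a $d$-fold cover of that of $L\backslash X$. Since $L$ is finite, only finitely many $L$-orbits meet both $A$ and $X\setminus A$. Hence there is an orbit contained in $A$, and another contained in $X\setminus A$. Join them by a simple path in the Schreier graph of $L\backslash X$. Its $d$ lifts are disjoint paths from $A$ to $X\setminus A$, so $d\le b$.

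Choose $L$ with $d$ maximal. For every finite normal subgroup $L'$, the groups $LL'$ and $L$ then have the same orbits. Hence the set $LA$ is $W$-invariant, and $\nu_A\le2|LA\setminus A|<\infty$ on $W$.
\end{proof}

\subsection{Spectral measures}
A sequence $(\xi_n)$ of unit vectors in unitary representations of a group $G$ is \emph{almost invariant} if $\|g\xi_n-\xi_n\|\to0$ for every $g\in G$. Call a subset $C\subset G$ \emph{rigid} if this convergence is uniform on $C$ for every almost invariant sequence. This is relative Property (T) for subsets, in the sense of \cite{Cor-rel}. A group with Property (T) is rigid in itself, because almost invariant vectors are close to invariant ones \cite[\S1.1]{BHV}.

The following is a variant of a well-known argument; compare \cite{CI,CT}.

\begin{lemma}\label{l-spectral}
Let $B\le L$ be normal subgroups of $G$. Suppose that $B$ is abelian and that the $L$-conjugacy class of every element of $B$ is finite. Let $C\subset G$ have rigid image in $G/L$. Let $(\xi_n)$ be almost invariant for $G$, and put $\psi_n(g)=\langle g\xi_n,\xi_n\rangle$. Then for each $b\in B$, the average of $\psi_n$ over the $L$-conjugacy class of $cbc^{-1}$ tends to $1$, uniformly in $c\in C$.
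\end{lemma}

\begin{proof}
The group $G$ acts on the Pontryagin dual $\widehat B$ and preserves the $\sigma$-algebra $\Sigma$ of $L$-invariant Borel sets. Let $\mu_n$ be the restriction to $\Sigma$ of the spectral measure of $\xi_n$. The measure associated with $g\xi_n$ is $g\mu_n$, so in total variation
\[\|g\mu_n-\mu_n\|\le2\|g\xi_n-\xi_n\|\to0.\]

Choose a $G$-quasi-invariant probability measure $\lambda_n$ on $\Sigma$ with $\mu_n\ll\lambda_n$, for instance a convex combination of all the translates of $\mu_n$. The Koopman representation of $G$ on $L^2(\widehat B,\Sigma,\lambda_n)$ is trivial on $L$. The unit vector $\eta_n=(d\mu_n/d\lambda_n)^{1/2}$ satisfies
\[\|g\eta_n-\eta_n\|^2\le\|g\mu_n-\mu_n\|\le2\|g\eta_n-\eta_n\|.\]
So $(\eta_n)$ is almost invariant for $G/L$. By rigidity, $\|c^{-1}\mu_n-\mu_n\|=\|\mu_n-c\mu_n\|$ tends to $0$ uniformly in $c\in C$.

For $\chi\in\widehat B$, let $\theta(\chi)$ be the average of $\chi$ over the $L$-conjugacy class of $b$. The function $\theta$ is $\Sigma$-measurable and $|\theta|\le1$. The average in the statement equals $\int\theta\,d(c^{-1}\mu_n)$. It is therefore uniformly close to $\int\theta\,d\mu_n$. The latter is the average of $\psi_n$ over a fixed finite set, so it tends to $1$.
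\end{proof}

\subsection{Metabelian kernels}
We use the following theorem of Shalom \cite[Theorem 6.7]{Shalom}. If $F$ is free of finite rank and $F/N$ has Property (T), then $N$ has a finite subset whose normal closure $N^\ast$ in $F$ is such that $F/N^\ast$ has Property (T).

\begin{proof}[Proof of Theorem \ref{t-intro-sharp}]
By Shalom's theorem, after replacing $K$ with a smaller normal subgroup of $G$, we may assume that $K$ is generated by a finite union $C$ of conjugacy classes of $G$. Let $B=[K,K]$, an abelian torsion normal subgroup of $G$. Apply Lemma \ref{l-spectral} in the group $G/B$, taking both normal subgroups to be $K/B$ and the subset to be the whole group. It shows that the conjugacy class of every element of $K/B$ is rigid in $G/B$. Hence the image of $C$ in $G/B$ is rigid.

Let $\nu$ be a proper cardinal-definite function on $G$. It is conditionally negative definite, so $\psi_n=e^{-\nu/n}$ is positive definite by Schoenberg's theorem. Thus $\psi_n(g)=\langle g\xi_n,\xi_n\rangle$ for an almost invariant sequence $(\xi_n)$. Each $\psi_n$ vanishes at infinity.

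Fix $b\in B$. We claim that its $K$-conjugacy class is finite. By Lemma \ref{l-spectral} with $L=B$, some $\psi_n$ is at least $1/2$ on $\{cbc^{-1}\colon c\in C\}$. So this set is finite, say equal to $\{c_ibc_i^{-1}\colon1\le i\le t\}$ with $c_i\in C$. The group $K$ acts on $B$ by conjugation through the abelian torsion group $K/B$, in which $c_1,\dots,c_t$ generate a finite subgroup $\Phi$. For $c\in C$ and $x\in\Phi$ we have
\[c\cdot(x\cdot b)=x\cdot(c\cdot b)\in\Phi\cdot b.\]
So the finite set $\Phi\cdot b$ is invariant under $K=\langle C\rangle$, which proves the claim.

We can now apply Lemma \ref{l-spectral} with $L=K$ and the subset $G$. For a given $b\in B$ and a suitable $n$, every $K$-conjugacy class contained in the $G$-conjugacy class of $b$ meets the finite set $\{\psi_n\ge1/2\}$. Hence the $G$-conjugacy class of $b$ is finite. Since $B$ is abelian and torsion, this class generates a finite normal subgroup. By Lemma \ref{l-finite-normal}, the group $B$ is finite.

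For large $n$, the average of $\xi_n$ over $B$ is non-zero. After normalization, these averages form an almost invariant sequence for $G/B$, with matrix coefficients vanishing at infinity. It follows that rigid subsets of $G/B$ are finite. So $C$ is finite, and $K$ is a finitely generated metabelian torsion group, hence finite. Therefore $G$ has Property (T). Then $\nu$ is bounded as well as proper, and $G$ is finite.
\end{proof}

\section{Groups of finite exponent}\label{s-burnside}

Let $B(m,n)$ be the free group of rank $m$ in the variety defined by the law $x^n=1$. By the Novikov--Adian theorem, it is infinite for $m\ge2$ and odd $n\ge665$ \cite{Adian}.

\begin{thm}\label{t-burnside}
Suppose that $B(m,n)$ is infinite, with $m<\infty$, and let $k\ge2$. Then there is an infinite $m$-generated group of exponent dividing $k^3n$ with Property PW. In particular, there are infinite $2$-generated groups with Property PW of exponent dividing $8n$ for every odd $n\ge665$, and of exponent dividing $p^4$ for every prime $p>665$.
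\end{thm}

\begin{proof}
Apply Theorem \ref{t-intro-cover} to $Q=B(m,n)$. The resulting group $G$ is infinite because it maps onto $Q$. For $g\in G$ we have $g^n\in K$, and so $g^{k^3n}=1$. For the last assertion, take $k=2$, respectively $k=n=p$.
\end{proof}

These groups have the Haagerup property, so they satisfy the Baum--Connes conjecture with coefficients \cite{HK}. For odd $n\ge665$ they are non-amenable, since $B(m,n)$ is non-amenable \cite{Adian-walks}. If we drop the bound on the exponent, we also get amenable examples.

\begin{proof}[Proof of Corollary \ref{c-intro-amenable}]
The first Grigorchuk group is an infinite finitely generated amenable $2$-group \cite{Grigorchuk}, and the Sierpi\'nski carpet group is finitely generated and amenable (see \cite{MNZ}). Apply Theorem \ref{t-intro-cover} to each of them with $k=2$. The resulting groups are amenable, because the kernels are solvable. The first one is an extension of $2$-groups, hence a $2$-group. It is not elementary amenable, since finitely generated elementary amenable torsion groups are finite \cite{Chou}.
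\end{proof}

\end{document}
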